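\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{r}
\DeclareMathOperator{\slk}{sl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\numberwithin{equation}{section}

\title[Cables of strongly quasipositive fibered knots]{Legendrian and transverse cables of\\ strongly quasipositive fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the non-simplicity found by Etnyre, LaFountain and Tosun among cables of positive torus knots occurs for every non-trivial strongly quasipositive fibered knot. Each such knot has cables with non-destabilizable Legendrian and transverse representatives arbitrarily far from maximal, and with representatives that stay distinct under arbitrarily many stabilizations. The same holds for a family of knots that need not be fibered. The proofs construct non-thickenable and partially thickenable solid tori in all these knot types. This proves one direction of a conjecture of LaFountain on uniform thickness. The other direction is false.
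\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be an oriented knot type in $(S^3,\xi_{std})$, with Seifert longitude $\lambda$ and meridian $\mu$. We give the curve $p\lambda+q\mu$, $p>0$, the slope $\frac qp$, and call its knot type the cable $\K_{(p,q)}$. Our slopes are the reciprocals of those in \cite{EH05,ELT,LaF}. Throughout, $\K$ has genus $g\geq1$ and
\[
m=2g-1.
\]

Legendrian cables of $\K$ are governed by the solid tori with convex boundary that represent $\K$. Such a solid torus \emph{thickens} if it lies in a concentric one with a different dividing slope. The knot type is \emph{uniformly thick} if each of its solid tori lies in a standard neighborhood of a Legendrian representative with maximal Thurston-Bennequin invariant.

Etnyre and Honda \cite{EH05} found non-thickenable tori for the right-handed trefoil and used them to produce a transversely non-simple cable. Etnyre, LaFountain and Tosun \cite{ELT} classified the solid tori and the cables of all positive torus knots. LaFountain \cite{LaF} found non-thickenable tori, and non-simple cables of the same slopes, for iterated positive cables of these knots. He conjectured that a fibered knot fails to be uniformly thick if and only if it is strongly quasipositive, and that a non-trivial fibered knot that is not uniformly thick has transversely non-simple cables.

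More recently, Chakraborty, Etnyre and Min \cite{CEM} reduced the classification of many cables to that of solid tori. Etnyre, Li and Tosun \cite{ELiT} found non-thickenable tori around the bindings of open books of genus one or with trivial monodromy, and conjectured that they exist for every open book. In $(S^3,\xi_{std})$ these results give infinite families of non-thickenable tori only for iterated torus knots. We first state our results in qualitative form.

\begin{theorem}\label{qual1}
Let $\K$ be a non-trivial strongly quasipositive fibered knot. Then $\K$ is not uniformly thick. Moreover, for any positive integers $n$ and $\nu$, some cable of $\K$ has Legendrian representatives $L$ and $L'$ with equal $\tb$ and $\rot$ and with the following properties.
\begin{enumerate}
\item $L$ does not destabilize, and $\tb(L)\leq\overline{\tb}-n$.
\item The transverse push-off of $L$ does not destabilize, and has $\slk\leq\overline{\slk}-2n$.
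\item $S_+^xS_-^y(L)$ and $S_+^xS_-^y(L')$ are not Legendrian isotopic for any $x<\nu$ and $y\geq0$. So the push-offs of $L$ and $L'$ remain distinct after fewer than $\nu$ stabilizations.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem applies to all non-trivial positive braid knots, algebraic knots and knots with a positive L-space surgery. It proves the ``if'' direction of LaFountain's conjecture, together with the statement about cables for these knots. Proposition~\ref{converse} disproves the ``only if'' direction.
\end{remark}

The method also reaches knots that are not fibered. Take a planar tree with its vertices colored alternately by two colors, and with weights $n_v\geq1$. For each vertex take an unknotted annulus with $n_v$ full twists, in the sense of the positive Hopf band. Plumb these along the tree, with each annulus of the first color above its neighbors. If the boundary is connected we call it a \emph{positive tree knot}. A tree with one edge gives a two-bridge knot of genus one, and weights $(1,n)$ give a twist knot. For these knots we recover the unbounded multiplicities that \cite{ELT} found for the trefoil.

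\begin{theorem}\label{qual2}
Theorem~\ref{qual1} also holds for positive tree knots. If $\K$ is a positive tree knot of genus one, then $\K_{(p,q)}$ is transversely non-simple for every $\frac qp\in(0,1)$. If $0<\frac qp\leq\frac1n$, this cable has at least $n-1$ non-destabilizable transverse representatives with $\slk=pq-p+q$, and they remain pairwise distinct after fewer than $q$ stabilizations.
\end{theorem}

\begin{remark}\label{conflict}
The preprint \cite{CEMR} states that the twist knots $K_{-2n}$, $n\geq2$, are uniformly thick. These are the positive tree knots with weights $(1,n)$, so Theorem~\ref{qual2} contradicts that statement. We have not located the source of the discrepancy in that paper. Remark~\ref{twist} isolates the short part of our argument on which this point depends.
\end{remark}

\subsection{Results for solid tori}
For $k\geq1$ put $e_k=\frac mk$. Consider a solid torus whose boundary has $2\gcd(m,k)$ dividing curves of slope $e_k$. Let $S^\pm(k)$ be the tight contact structure on it in which a meridional ruling curve has rotation number $\pm(k-1)$.

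A solid torus $N_k^+\subset(S^3,\xi_{std})$ representing $\K$ is \emph{reversible of level $k$} if it is a copy of $S^+(k)$ and replacing it by $S^-(k)$ gives a tight contact structure. That structure is again $\xi_{std}$ \cite{El92}, so we obtain a second solid torus $N_k^-$ with the same complement.

\begin{theorem}\label{exist}
A non-trivial strongly quasipositive fibered knot has reversible tori of all sufficiently large levels. A positive tree knot has reversible tori of every level $k\geq1$.
\end{theorem}

When $k\geq2$ is prime to $m$, let $a_k<e_k<c_k$ be the smallest and largest rational numbers joined to $e_k$ by an edge of the Farey tessellation. The interval $(a_k,c_k)$ is the \emph{interval of influence} of \cite{ELT}.

\begin{theorem}\label{thick}
Suppose that $\K$ has a reversible torus of level $k$.
\begin{enumerate}
\item The tori $N_k^\pm$ do not thicken.
\item If $k\geq2$ is prime to $m$, then no solid torus in $N_k^\pm$ with slope in $(a_k,e_k]$ thickens past the slope $e_k$.
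\end{enumerate}
\end{theorem}

In other manifolds we prove the existence half of the conjecture of \cite{ELiT} when the Euler class vanishes. This includes all homology spheres.

\begin{theorem}\label{other}
Let $\K$ be the connected binding of an open book of genus $g\geq1$ supporting $(Y,\xi)$, where $e(\xi)=0$. For all large $k$ prime to $m$, there is a non-thickenable solid torus of slope $e_k$ representing $\K$.
\end{theorem}

\subsection{Results for cable knots}
Let $k\geq2$ be prime to $m$ and let $\frac qp\in(a_k,c_k)$. Write $v(t)$ for the primitive vector of slope $t$ with positive first coordinate. There are unique integers $\nu\geq1$ and $n\geq0$ with
\begin{equation}\label{nu}
(p,q)=\nu\,v(e_k)+n\,v(a_k)\ \text{ if }\tfrac qp\leq e_k,\qquad
(p,q)=\nu\,v(e_k)+n\,v(c_k)\ \text{ if }\tfrac qp> e_k.
\end{equation}
Put $h=\max\{kq-mp,0\}$. Thus $h=0$ in the first case and $h=n$ in the second.

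\begin{theorem}\label{main}
With this notation, suppose that $\K$ has a reversible torus of level $k$. Then $\K_{(p,q)}$ is neither Legendrian nor transversely simple. More precisely:
\begin{enumerate}
\item The maximal self-linking number of $\K_{(p,q)}$ is $pq+pm-q$.
\item There is a non-destabilizable Legendrian representative $L_k$ with
\[
\tb(L_k)=pq-h,\qquad \rot(L_k)=pm-q+h.
\]
\item Its transverse push-off $T_k$ does not destabilize, and its self-linking number $pq-pm+q-2h$ is not maximal.
\item For $0\leq x<\nu$, the $x$-fold stabilization of $T_k$ is not obtained by stabilizing any transverse knot whose self-linking number exceeds that of $T_k$.
\end{enumerate}
\end{theorem}

\begin{remark}
For torus knots these intervals and the bound $\nu$ agree with the classification in \cite{ELT}, so they cannot be improved in general. We do not obtain a complete classification of cables for other companions, and for those we prove only that $\nu$ is a lower bound.

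We also give no formula for the first level in Theorem~\ref{exist}. It cannot be bounded independently of the knot. The $(2,1)$-cable of the $(2,2n+1)$-torus knot is fibered and strongly quasipositive \cite{Hed08}, with $m=4n-1$ and $\overline{\tb}=2$ \cite{ELT}. No solid torus has slope above $\overline{\tb}+1$, so any level satisfies $k\geq(4n-1)/3$.
\end{remark}

The arguments of \cite{EH05,ELT,LaF} for solid tori use a Seifert fibration of all or part of the knot complement. We use reversibility instead. It rules out a thickening because one of the two fillings would disagree in sign with it. Sutured Floer homology then shows that reversibility can be detected from a thinner solid torus.

Section~\ref{sec:pre} collects preliminaries. Section~\ref{sec:tori} proves Theorems~\ref{exist} and~\ref{thick}, and Section~\ref{sec:cables} proves the results on cables. Section~\ref{sec:other} treats other manifolds and the converse in LaFountain's conjecture.

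\section{Preliminaries}\label{sec:pre}

We assume familiarity with convex surfaces \cite{Honda,EH01}. Solid tori have convex boundary, and nested solid tori are concentric. We do not distinguish solid tori that are isotopic through solid tori with convex boundary. A \emph{layer} is a contact $T^2\times I$ with convex boundary.

\subsection{The Farey tessellation}\label{sec:farey}
Let $k\geq2$ be prime to $m$, and drop the subscript from $a_k,e_k,c_k$. The slopes $a,e,c$ span a Farey triangle, and $v(a)+v(c)=v(e)$. The interval $(a,c)$ contains no integer. Also $0\leq a$, $c\leq m$ and $c-e\leq\frac1k$. Since Farey edges do not cross, every Farey neighbor of a slope in $(a,e]$ is at least $a$.

The slopes $u_i$ with $v(u_i)=v(e)+i\,v(a)$, $i\geq0$, decrease from $e$ to $a$. Each triple $a,u_{i+1},u_i$ spans a Farey triangle.

\subsection{Convex tori}\label{sec:convex}
Call a solid torus \emph{minimal} if it has two dividing curves. A \emph{reduction} of $N$ is a minimal solid torus in $N$ with the same slope. We use the following consequences of the classification in \cite{Honda}.

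In a tight solid torus $N$, every rational slope below that of $N$ is realized by a minimal solid torus, and no larger slope occurs. Reductions exist, and every minimal solid torus in $N$ lies in one. The layer between two nested minimal solid tori is invariant if their slopes agree. Otherwise it factors into basic slices along the shortest Farey path, and every intermediate slope is realized in it.

We also need a dichotomy for an arbitrary layer attached to a solid torus.
\begin{itemize}
\item[$(*)$] Suppose both boundary tori have two dividing curves of the same slope. Then the layer is either contactomorphic to an invariant one, or contains a boundary-parallel convex torus with meridional dividing curves.
\end{itemize}
This follows from \cite{Honda} if the layer is tight, and from \cite{El89} if it is overtwisted.

For a solid torus $N$ let $f_N\colon H_1(\partial N)\to\Z$ be the linear function that gives the rotation numbers of ruling curves and Legendrian divides \cite[Section~2.4]{ELT}. For $N'\subset N$, the difference $f_N-f_{N'}$ is the relative Euler class of the layer between them. If this layer is a basic slice from slope $\frac{q'}{p'}$ to slope $\frac{q''}{p''}$, then
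\begin{equation}\label{slice}
(f_N-f_{N'})(x\lambda+y\mu)=\pm\big((p''-p')y-(q''-q')x\big).
\end{equation}
We call $\pm$ the sign of the slice.

In $S^\pm(k)$ a convex meridional disk has $k$ dividing arcs. The condition $f(\mu)=\pm(k-1)$ forces all of them to be boundary-parallel and to cut off half-disks of one sign. This determines the contact structure.

A torus is \emph{mixed} if it lies between two basic slices of opposite signs. The next lemma, and the idea of its proof, are due to Etnyre, Li and Tosun \cite{ELiT}. We prove the form that we need.

\begin{lemma}\label{mixed}
In $(S^3,\xi_{std})$, the boundary of a solid torus $N$ of positive non-integral slope $t$ is not mixed.
\end{lemma}

\begin{proof}
Suppose it is mixed. The theorem of Christian and Menke \cite[Theorem~1.1]{CM} gives a Farey neighbor $r$ of $t$ with the following property. Let $Y_1$ and $Y_2$ be obtained from $N$ and from its complement by gluing in tight solid tori with meridional slope $r$. Then $B^4$ is obtained by attaching a round $1$-handle to an exact filling $W$ of $Y_1\sqcup Y_2$. In particular $\chi(W)=1$.

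We have $r\neq\infty$ because $t\notin\Z$. If $r=0$, a Legendrian divide on a torus of slope $0$ in $N$ bounds an overtwisted disk in $Y_1$, which is impossible. So both $Y_i$ are rational homology spheres. They cut $S^4\supset B^4$ into two rational homology balls and a middle piece of Euler characteristic $0$. Now $W$ is the middle piece or the union of the two balls, so $\chi(W)$ is $0$ or $2$. This is a contradiction.
\end{proof}

Let $N\subset S^3$ be minimal, with slope $\frac{q'}{p'}\in(n,n+1)$ for an integer $n\geq0$. Factor the layer from slope $n$ to $\partial N$ into basic slices in any way. By Lemma~\ref{mixed} they all have one sign $\pm$, and \eqref{slice} gives $f_N(\mu)=\pm(p'-1)$. We call $N$ \emph{positive} or \emph{negative} accordingly. Every basic slice in $N$ with slopes in $[n,n+1)$ then has the sign of $N$.

\subsection{Legendrian knots on tori}\label{sec:legs}
For a Legendrian knot we write $\slk=\tb-\rot$ for the self-linking number of its transverse push-off. Two push-offs are transversely isotopic if and only if the Legendrian knots have a common negative stabilization. Positive stabilization stabilizes the push-off \cite{EH01}.

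For $p,q>0$ the cable $\K_{(p,q)}$ has a Seifert surface of Euler characteristic $q-pm-pq$. So the Bennequin inequality gives
\begin{equation}\label{benn}
\tb+|\rot|\leq pq+pm-q.
\end{equation}

Say that $N$ \emph{carries} a Legendrian cable $L$ if $L$ is a $(p,q)$-curve on $\partial N$. We use two standard facts for $p\geq2$; see \cite{EH05} and \cite[Sections~2.2 and~3.3]{ELT}.
\begin{enumerate}
\item If $\tb(L)<pq$, some solid torus carries $L$. A solid torus that carries $L$ also carries all its stabilizations.
\item If $\tb(L)<pq$, any two solid tori carrying $L$ are joined by a sequence of solid tori carrying $L$, in which consecutive terms differ by one bypass attached from the inside or the outside.
\end{enumerate}
The second fact is isotopy discretization applied to the cabling annulus, which is unique up to isotopy.

\subsection{Sutured Floer homology of solid tori}\label{sec:sfh}
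Let $\F=\Z/2$. For a contact solid torus $N$ put $V(N)=SFH(-N,-\Gamma_{\partial N})$, with contact class $EH(N)$. A layer $Z$ attached to $\partial N$ induces a gluing map $\Phi_Z\colon V(N)\to V(N\cup Z)$. If $N\subset S^3$, the complement of $N$ and of a Darboux ball induces a map
\[
\Phi_N\colon V(N)\to\widehat{HF}(-S^3)=\F.
\]
Gluing maps compose under stacking, send contact classes to contact classes, and are isomorphisms for invariant layers \cite{HKM,JZ}. In particular, let $\zeta$ be any contact structure on $N$ with the same boundary. Then $\Phi_N(EH(\zeta))\neq0$ exactly when replacing $\xi_{std}|_N$ by $\zeta$ gives a tight structure on $S^3$.

The space $V(N)$ splits over relative $\mathrm{Spin}^c$ structures. We index these by their difference from that of the given contact structure, which lies in $H^2(N,\partial N)\cong\Z$. This gives $V(N)=\bigoplus_jV(N,j)$. We choose the generator so that, for $N=S^+(k)$, the class $EH(S^-(k))$ has index $k-1$. Gluing maps extend $\mathrm{Spin}^c$ structures by that of the layer \cite{Ju16}, so $\Phi_Z$ preserves the index.

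We use three further results.
\begin{enumerate}
\item[(F1)] If $N$ is minimal of slope $\frac{q'}{p'}$, then $\dim V(N)=p'$ and $\dim V(N,j)\leq1$ for all $j$ \cite[Proposition~9.1]{Ju10}.
\item[(F2)] If the dividing curves are meridional, then $V(N)=0$, since the sutured manifold is irreducible and not taut \cite{Ju06}.
\item[(F3)] The gluing maps of the three bypasses in a bypass triangle form an exact triangle. This is due to Honda; see \cite[Theorem~6.2]{EVZ} and \cite{LS}.
\end{enumerate}

\section{Solid tori in $S^3$}\label{sec:tori}

\subsection{Construction of reversible tori}\label{sec:construct}
The contact forms below generalize the standard family on $T^3$ and the Legendrian Seifert fibrations that underlie \cite{EH05,ELT}.

Let $(\Sigma,\phi)$ be an open book for a manifold $Y$, with connected binding and $\chi(\Sigma)=-m$. Let $M$ be the mapping torus, with angle $\theta\in\R/2\pi\Z$ and suspension field $\partial_\theta$. Write $Y=M\cup N$, where $N=S^1\times D^2$ has coordinates $(z,r,\theta)$. On $\partial M$ the $z$-circles are longitudes and the $\theta$-circles are meridians.

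Call a $1$-form $\beta$ on $M$ \emph{horizontal} if $\beta(\partial_\theta)=0$. Write $\dot\beta$ for its Lie derivative along $\partial_\theta$, and $d_\Sigma\beta$ for its differential along the pages. For a constant $C$, the form $C\,d\theta+\beta$ is a positive contact form exactly when
\begin{equation}\label{contact}
C\,d_\Sigma\beta+\dot\beta\wedge\beta>0\quad\text{on each page.}
\end{equation}

Suppose that $\alpha$ is a positive contact form on $M$ with $\alpha(\partial_\theta)>0$ on $\partial M$. Then $\ker\alpha$ has a natural extension to $Y$. Use a Legendrian vector field transverse to $\partial M$ to define the collar coordinate $r$. On the collar, $\ker\alpha=\ker(d\theta+H\,dz)$ with $\partial_rH<0$. Extend $H$ over $N$ minus its core, keeping $\partial_rH<0$, so that $H=r^{-2}$ near $r=0$. This defines a contact structure $\xi(\alpha)$ on $Y$ with the core transverse.

The choices form a contractible set and can be made in families. By Gray's theorem, the pair consisting of $\xi(\alpha)$ and the core depends, up to isotopy, only on the homotopy class of $\alpha$ among such forms. Taking $H$ as a coordinate embeds $N$ in the standard rotationally symmetric model, so $N$ is tight. Each $\theta$-circle on $\partial M$ bounds a disk in $N$ with a single elliptic singularity, so it has self-linking number $-1$.

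Now suppose that $\beta_1,\beta_2$ are horizontal forms that are \emph{closed on each page} and satisfy $\beta_1\wedge\beta_2>0$ there. For an integer $j$ put
\[
\alpha_j=\cos(j\theta)\,\beta_1-\sin(j\theta)\,\beta_2.
\]
On $\partial M$ write $\beta_1(\partial_z)+i\beta_2(\partial_z)=\rho e^{i\psi}$ with $\rho>0$, and set $\Psi=j\theta+\psi$. Call $j$ \emph{admissible} if $\dot\alpha_j\wedge\alpha_j>0$ on $M$ and $\partial_\theta\Psi>0$ on $\partial M$. We have
\[
\dot\alpha_j\wedge\alpha_j=j\,\beta_1\wedge\beta_2+O(1),
\]
so all large $j$ are admissible. If the $\beta_i$ are invariant under $\partial_\theta$, every $j\geq1$ is admissible. Let $k$ be the degree of $\Psi$ along a meridian. It differs from $j$ by a constant.

\begin{proposition}\label{fill}
If $j$ is admissible, then $(M,\ker\alpha_j)$ has convex boundary with $2\gcd(m,k)$ dividing curves of slope $e_k$. Gluing in either $S^+(k)$ or $S^-(k)$ gives, up to coorientation, the contact structure supported by $(\Sigma,\phi)$. The binding is a core of the solid torus.
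\end{proposition}

\begin{proof}
The restriction of $\alpha_j$ to $\partial M$ is $\rho\cos\Psi\,dz$. By the Poincar\'e--Hopf theorem, $\Psi$ has degree $\chi(\Sigma)=-m$ along a longitude. So $\partial M$ is a convex torus in standard form, ruled by meridians. Its Legendrian divides are the $2\gcd(m,k)$ components of $\{\cos\Psi=0\}$, and they have slope $\frac mk$.

Let $\epsilon>0$. We claim that $\xi(\epsilon\,d\theta+\alpha_j)$ and $\xi(\epsilon\,d\theta-\alpha_j)$ are both supported by the open book. As in \cite{TW}, choose a horizontal form $\omega$ with $d_\Sigma\omega>0$ that is standard near $\partial M$. Consider the forms
\[
C\,d\theta+\beta,\qquad \beta=\pm\tau\alpha_j+\eta\,\omega.
\]
Since $d_\Sigma\alpha_j=0$, condition \eqref{contact} reads
\[
C\eta\,d_\Sigma\omega+\dot\beta\wedge\beta>0.
\]
Start at $(C,\tau,\eta)=(\epsilon,1,0)$ and deform in three steps.
\begin{enumerate}
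\item Increase $\eta$ to an $\eta_0>0$ so small that $\dot\beta\wedge\beta$ stays positive.
\item Increase $C$ until the first term dominates the second for all $\tau\in[0,1]$.
\item Decrease $\tau$ to $0$.
\end{enumerate}
All these forms are contact and positive on $\partial_\theta$. The last is the Thurston--Winkelnkemper form $C\,d\theta+\eta_0\omega$, whose extension over $N$ is the supported structure. This proves the claim.

Let $\xi^\pm$ be these two structures, cooriented on $M$ by $\alpha_j\pm\epsilon\,d\theta$. Remove a thin collar from $M$ to get $M'$. The collar is foliated by tori that are convex for $\alpha_j$, and they remain convex when $\epsilon$ is small. Gray's theorem gives contact embeddings of $(M',\ker\alpha_j)$ in $(M,\xi^\pm)$ that converge smoothly to the inclusion as $\epsilon\to0$. So both $\xi^\pm$ are obtained by gluing a tight solid torus to $(M,\ker\alpha_j)$.

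It remains to identify these solid tori. A meridional ruling curve $\gamma$ of $\partial M'$ has $\tb(\gamma)=-k$. For small $\epsilon$, its Legendrian image in $\xi^\pm$ is $C^1$-close to the $\theta$-circle $\gamma$ itself. That circle is positively transverse to $\xi^+$ and negatively transverse to $\xi^-$. It is therefore the positive, respectively negative, transverse push-off of the image. It is also transversely isotopic to a $\theta$-circle on $\partial M$. Hence $\tb(\gamma)\mp\rot(\gamma)=-1$ in $\xi^\pm$, which gives $\rot(\gamma)=\mp(k-1)$. The two solid tori are $S^-(k)$ and $S^+(k)$.
\end{proof}

\begin{lemma}\label{coframe}
If the contact structure supported by $(\Sigma,\phi)$ has Euler class zero, then forms $\beta_1,\beta_2$ as above exist.
\end{lemma}

\begin{proof}
On $M$, the contact planes and the tangent planes to the pages are both complementary to $\partial_\theta$. So the latter form a trivial bundle. Thus $\Sigma$ has a positive coframe $b$ that is homotopic to $\phi^*b$.

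Since $\Sigma$ has non-empty boundary, taking differentials gives a bijection from regular homotopy classes of immersions $\Sigma\to\R^2$ to homotopy classes of coframes \cite{Ph}. Choose an immersion $F_0$ corresponding to $b$. Then $F_0$ and $F_0\circ\phi$ are regularly homotopic. A regular homotopy, made stationary near its ends, defines a smooth map $(F_1,F_2)\colon M\to\R^2$ that immerses each page preserving orientation. Let $\beta_i$ be the horizontal form that agrees with $dF_i$ on the pages.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
A strongly quasipositive fibered knot supports $\xi_{std}$ \cite{Hed10}. So the first statement follows from Lemma~\ref{coframe} and Proposition~\ref{fill}.

For a positive tree knot, build the abstract plumbed surface $\Sigma$ from flat cylinders. Use horizontal cylinders for one color and vertical cylinders for the other, glue them along squares by translations, and round the boundary. The forms $dx$ and $dy$ are then globally defined and closed. Apply Proposition~\ref{fill} with $\phi=\mathrm{id}$ and
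\[
\alpha_k=\cos(k\theta)\,dx-\sin(k\theta)\,dy,\qquad k\geq1.
\]
Both fillings of $M=\Sigma\times S^1$ give the Stein fillable structure on $\#^{2g}S^1\times S^2$.

The cores of the vertical cylinders in the page $\theta=0$ are Legendrian. So are the cores of the horizontal cylinders in the page $\theta=\frac{\pi}{2k}$. In both cases the contact framing is the page framing. Stabilize the core belonging to $v$ exactly $n_v-1$ times, and perform Legendrian surgery on all the cores. This takes place inside $M$ and misses the page $\theta=\frac{\pi}{4k}$. Both fillings of the surgered manifold are Stein fillable, hence tight.

Smoothly, the surgery on the core belonging to $v$ has framing $-n_v$ relative to the page. For a single annulus, this surgery turns $S^1\times S^2$ into $S^3$ and the page into an unknotted annulus with $n_v$ full twists. The open book $(\Sigma,\mathrm{id})$ is the Murasugi sum of the trivial annular open books, and each surgery curve lies in its own summand. So the surgered manifold is $S^3$, and the page $\theta=\frac{\pi}{4k}$ is the required plumbing.

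For $k=1$ the solid torus is a standard neighborhood of a Legendrian knot with $\tb=-\chi(\Sigma)$. So $\Sigma$ has minimal genus, and the solid tori are reversible of level $k$ for every $k\geq1$.
\end{proof}

\subsection{Non-thickenable tori}

\begin{lemma}\label{rotzero}
For a reversible torus, $f_{N_k^\pm}(\lambda)=0$.
\end{lemma}

\begin{proof}
The number $R=f_{N_k^\pm}(\lambda)$ can be computed on a Seifert surface in the common complement, so it is the same for both signs. Let $(p,q)=v(e_k)$. A Legendrian divide on $\partial N_k^\pm$ has $\tb=pq$ and $\rot=pR\pm q(k-1)$. Since $pm=qk$, inequality \eqref{benn} gives $|pR\pm q(k-1)|\leq q(k-1)$ for both signs. Hence $R=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thick}(1)]
Suppose that $N_k^+$ or $N_k^-$ thickens. The added layer lies in the common complement $M$, so it is present for both fillings.

If $k=1$, the layer contains a Legendrian divide of slope $\frac qp>m$. This has $\tb=pq$, which contradicts \eqref{benn}.

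If $k\geq2$ is prime to $m$, then $M$ contains a basic slice adjacent to its boundary, of some sign $\pm$. The filling $S^\mp(k)$ contains a basic slice of sign $\mp$ adjacent to its boundary. So $\partial N_k^\mp$ is mixed, contradicting Lemma~\ref{mixed}.

Finally let $\gcd(m,k)>1$. Then $M$ contains a boundary-parallel convex torus with two dividing curves of slope $e_k$. Join meridional ruling curves on this torus and on $\partial M$ by a convex annulus. By the Imbalance Principle, one of its dividing arcs joins two adjacent endpoints on $\partial M$. In one of $S^\pm(k)$, the meridional disk has a dividing arc joining the same two points. The union of the disk and the annulus then has a closed dividing curve. By Giroux's criterion that filling is overtwisted, a contradiction.
\end{proof}

\begin{remark}\label{twist}
In genus one, the failure of uniform thickness needs neither Lemma~\ref{mixed} nor Floer homology. If $N_2^+$ thickened to slope $1$, its complement would contain a basic slice from $\frac12$ to $1$, of some sign $\pm$. The filling $S^\mp(2)$ contains a basic slice from $0$ to $\frac12$ of sign $\mp$. Since $0$ and $1$ are Farey neighbors, the union of these slices is overtwisted \cite{Honda}. But both fillings constructed in the proof of Theorem~\ref{exist} are Stein fillable.
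\end{remark}

\subsection{Partially thickenable tori}\label{sec:partial}
Fix $k\geq2$ prime to $m$ and a reversible torus $N_k^+$. Use the notation $a,e,c$ of Section~\ref{sec:farey}. For a minimal solid torus $N$ of slope $\frac{q'}{p'}$, consider the condition
\begin{equation}\label{rotformula}
f_N(x\lambda+y\mu)=(m-q')x+(p'-1)y.
\end{equation}
It holds for $N_k^+$ by Lemma~\ref{rotzero}. By \eqref{slice}, it is preserved by adding or removing a positive basic slice.

Call a minimal solid torus $N\subset S^3$ representing $\K$ \emph{$k$-rigid} if
\begin{itemize}
\item its slope lies in $(a,e]$,
\item it satisfies \eqref{rotformula}, so in particular it is positive, and
\item $\Phi_N$ is non-zero on $V(N,k-1)$.
\end{itemize}
The torus $N_k^+$ is $k$-rigid, because $\Phi_{N_k^+}(EH(S^-(k)))\neq0$. The last condition is similar in spirit to the detection of Giroux torsion with twisted coefficients in \cite{GH}. The next lemma shows that it passes to thinner solid tori.

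\begin{lemma}\label{iso}
Let $N'\subset N$ be minimal solid tori with slopes in $(a,e]$, with $N$ positive. Then the gluing map $V(N',k-1)\to V(N,k-1)$ is an isomorphism of one-dimensional spaces.
\end{lemma}

\begin{proof}
By attaching positive basic slices, embed $N$ abstractly in $S=S^+(k)$. For large $l$ there is a minimal $N''\subset N'$ of slope $u_l$. The layer from $N''$ to $S$ factors into basic slices from $u_{i+1}$ to $u_i$, for $0\leq i<l$.

Each of these slices is a bypass attachment, and the third slope in its bypass triangle is $a$. Let $b$ be the denominator of $a$. By (F1), the three spaces in the exact triangle have dimensions $k+(i+1)b$, $k+ib$ and $b$. The first dimension is the sum of the other two, so the gluing map of the slice is onto. Hence the composite
\[
V(N'',k-1)\to V(N',k-1)\to V(N,k-1)\to V(S,k-1)
\]
is onto. The last space contains $EH(S^-(k))\neq0$, and each space has dimension at most one. So all three maps are isomorphisms.
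\end{proof}

A solid torus with many dividing curves can have several reductions. We must check that the choice does not matter.

\begin{lemma}\label{reduction}
If $N_0$ and $N_1$ are reductions of $N\subset S^3$, then $f_{N_0}=f_{N_1}$. Moreover, $\Phi_{N_0}$ is non-zero on $V(N_0,j)$ if and only if $\Phi_{N_1}$ is non-zero on $V(N_1,j)$.
\end{lemma}

\begin{proof}
Call an abstract layer $Z$ attached to $\partial N$ a \emph{template} if its outer boundary has two dividing curves with the slope of $N$. We first show that the maps $\Phi_Z$, as $Z$ ranges over templates, are jointly injective on $V(N)$. The proof is by induction on the number of dividing curves, the case of two curves being trivial.

Suppose there are at least four, and label four consecutive ones $1,2,3,4$. Let $B$ and $B'$ be the layers of bypasses attached from the outside along arcs crossing $1,2,3$ and $2,3,4$ respectively. Each removes two dividing curves. By (F3), $\ker\Phi_B$ is the image of $\Phi_A$, where $A$ is the layer of a bypass attached from the inside along the arc crossing $1,2,3$.

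The layers $A$ and $B'$ are non-rotative, so each is determined by the dividing set of an annulus crossing the dividing curves \cite[Section~5]{Honda}. Each of these two annuli has one boundary-parallel arc. The two arcs surround curves $2$ and $3$ respectively, so they share exactly one endpoint. Hence all arcs on the union of the annuli run from one side to the other, and $A\cup B'$ is invariant. So $\Phi_{B'}\Phi_A$ is an isomorphism and $\ker\Phi_B\cap\ker\Phi_{B'}=0$. This completes the induction.

Let $Z_i$ be the layer between $N_i$ and $N$. Let $w_i$ generate $V(N_i,j)$, with $w_i=0$ if this space is zero. Fix a template $Z$ and apply $(*)$ to the layers $Z_i\cup Z$.
\begin{itemize}
\item If $N\cup Z$ is tight, both layers are invariant. Then both classes $\Phi_Z\Phi_{Z_i}(w_i)$ generate $V(N\cup Z,j)$, so they are equal by (F1).
\item If $N\cup Z$ is overtwisted, neither layer is invariant, since the $N_i$ are tight. So both contain a torus with meridional dividing curves, and both classes vanish by (F2).
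\end{itemize}
Joint injectivity gives $\Phi_{Z_0}(w_0)=\Phi_{Z_1}(w_1)$. Applying $\Phi_N$ gives $\Phi_{N_0}(w_0)=\Phi_{N_1}(w_1)$.

Finally, $EH(N)\neq0$, so joint injectivity provides a template with $N\cup Z$ tight. Both layers $Z_i\cup Z$ are then invariant. So $Z_0$ and $Z_1$ have the same relative Euler class, and $f_{N_0}=f_{N_1}$.
\end{proof}

We may therefore call any solid torus \emph{$k$-rigid} if one, and hence each, of its reductions is $k$-rigid.

\begin{proposition}\label{rigid}
Let $N$ be $k$-rigid.
\begin{enumerate}
\item Every solid torus containing $N$ is $k$-rigid. In particular its slope is at most $e$.
\item Every solid torus in $N$ of slope greater than $a$ is $k$-rigid.
\item Every minimal solid torus in $N$ of slope $a$ satisfies \eqref{rotformula}.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N'$ be the other solid torus. Replace the smaller of $N$ and $N'$ by a reduction, and the larger by a reduction containing it. By Lemma~\ref{reduction} we may thus assume that both are minimal.

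In (2) and (3), all basic slices between $N'$ and $N$ are positive by Section~\ref{sec:convex}. So \eqref{rotformula} holds for $N'$. In (2), Lemma~\ref{iso} shows that $\Phi_{N'}$ is non-zero on $V(N',k-1)$.

For (1), suppose first that $N'$ has slope at most $e$. The positive solid torus $N$ contains a positive basic slice, so $N'$ is positive and satisfies \eqref{rotformula}. The map $\Phi_N$ factors through $\Phi_{N'}$ by a map that preserves the index. So $N'$ is $k$-rigid.

Now suppose that $N'$ has slope greater than $e$. There is a minimal $N''$ of slope $e$ between $N$ and $N'$, and it is $k$-rigid by the previous paragraph. Thus $N''$ is a copy of $S^+(k)$, and $V(N'',k-1)$ is spanned by $EH(S^-(k))$. It follows that $\Phi_{N''}(EH(S^-(k)))\neq0$, so $N''$ is reversible. But $N''$ thickens to $N'$, contradicting Theorem~\ref{thick}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thick}(2)]
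For $N_k^+$ this follows from parts (2) and (1) of Proposition~\ref{rigid}. Reversing the coorientation exchanges the roles of $N_k^+$ and $N_k^-$.
\end{proof}

\subsection{Legendrian knots on tori}\label{sec:knotsontori}
Keep the notation above, and fix $\frac qp\in(a,c)$ with $\nu$ and $h$ as in \eqref{nu}. For a slope $t=\frac{q'}{p'}$ put
\[
\Delta(t)=p'q-q'p,\qquad\text{and let}\qquad \sigma=pq-pm+q.
\]
Since $\Delta$ is linear in $v(t)$, equation \eqref{nu} gives
\begin{equation}\label{delta}
\Delta(a)=h+\nu,\qquad \max\{\Delta(t),0\}\geq h\quad\text{for }t\in(a,e].
\end{equation}
Suppose a minimal solid torus of slope $t$ satisfies \eqref{rotformula}. Then a ruling curve or Legendrian divide of slope $\frac qp$ on its boundary has
\begin{equation}\label{invariants}
\tb=pq-|\Delta(t)|,\qquad \rot=pm-q+\Delta(t).
\end{equation}

\begin{lemma}\label{bound}
Suppose $N$ has slope $t$ and has a reduction satisfying \eqref{rotformula}. Then every Legendrian $(p,q)$-cable $L$ carried by $N$ satisfies
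\[
\slk(L)\leq\sigma-2\max\{\Delta(t),0\}.
\]
\end{lemma}

\begin{proof}
Let $L_0$ be a ruling curve or Legendrian divide of slope $\frac qp$ on the reduction. By \eqref{invariants}, $\slk(L_0)$ equals the stated bound. Join $L$ to $L_0$ by a convex annulus $A$ in the layer between the two tori.

No dividing arc of $A$ has both ends on $L_0$. Such an arc would give a bypass changing the slope of the reduction inside $N$. Let $l$ be the number of arcs with both ends on $L$. Then $\tb(L)=\tb(L_0)-l$, and
\[
|\rot(L)-\rot(L_0)|=|\chi(A_+)-\chi(A_-)|\leq l.
\]
Hence $\slk(L)\leq\slk(L_0)$.
\end{proof}

We now define $L_k$. If $\frac qp\leq e$, it is a Legendrian divide on a minimal solid torus of slope $\frac qp$ in $N_k^+$. If $\frac qp>e$, it is a ruling curve of slope $\frac qp$ on $\partial N_k^+$. By \eqref{invariants} it has the invariants stated in Theorem~\ref{main}, and $\slk(L_k)=\sigma-2h$. The next argument follows the state traversal of \cite{EH05,ELT}.

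\begin{proposition}\label{traverse}
If $0\leq x<\nu$ and $y\geq1$, then every solid torus carrying $L=S_+^xS_-^y(L_k)$ is $k$-rigid.
\end{proposition}

\begin{proof}
The solid torus used to define $L_k$ carries $L$, and it is $k$-rigid by Proposition~\ref{rigid}(2). By Section~\ref{sec:legs}, it is enough to consider solid tori $N$ and $N'$ that carry $L$ and differ by a bypass, with $N$ $k$-rigid.

If the bypass is attached from the outside, then $N'$ is $k$-rigid by Proposition~\ref{rigid}(1). If it is attached from the inside, the slope is unchanged or moves to a Farey neighbor, so it remains at least $a$. If it is greater than $a$, then $N'$ is $k$-rigid by Proposition~\ref{rigid}(2).

If the slope of $N'$ equals $a$, then it has changed, so $N'$ is minimal. By Proposition~\ref{rigid}(3), Lemma~\ref{bound} and \eqref{delta},
\[
\sigma-2h-2x=\slk(L)\leq\sigma-2h-2\nu.
\]
This contradicts $x<\nu$.
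\end{proof}

\section{Non-simple cables}\label{sec:cables}

\begin{proof}[Proof of Theorem~\ref{main}]
Repeat the construction of $L_k$ in $N_k^-$. The resulting knot has $\tb=pq-h$ and $\rot=-(pm-q+h)$. Its push-off attains the bound \eqref{benn}, which proves (1). Since $\frac qp<c_k\leq m$, we have $pm-q>0$. So $\slk(T_k)$ is not maximal.

To prove (4), suppose the $x$-fold stabilization of $T_k$ is obtained by stabilizing $T'$, where $x<\nu$. Choose a Legendrian approximation $L'$ of $T'$ with $\tb(L')<pq$, and a solid torus $N$ carrying it. For some $y\geq1$, the knot $S_+^xS_-^y(L_k)$ is Legendrian isotopic to a stabilization of $L'$. So, after a contact isotopy, $N$ carries it too. By Proposition~\ref{traverse}, $N$ is $k$-rigid. Lemma~\ref{bound} and \eqref{delta} now give
\[
\slk(T')\leq\sigma-2h=\slk(T_k).
\]
This proves (4), and the case $x=0$ completes the proof of (3).

By (3), $L_k$ is not a positive stabilization. It is not a negative stabilization, because $\tb(L_k)+\rot(L_k)$ attains the bound \eqref{benn}. This proves (2).

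Finally, stabilizing a transverse knot of maximal self-linking number gives a knot with the same self-linking number as $T_k$ that is not isotopic to $T_k$. So the cable is not transversely simple, and hence not Legendrian simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{qual1}]
We use only that $\K$ has reversible tori of all large levels, so the proof also covers positive tree knots. By Theorem~\ref{thick} there are non-thickenable tori of infinitely many slopes, so $\K$ is not uniformly thick.

By increasing $n$ we may assume $\gcd(n,\nu)=1$. Fix a level $j>m$ prime to $m$. Since $c_k\to0$, there is a level $k$ prime to $m$ with $c_k<e_j$. Put
\[
(p,q)=\nu\,v(e_k)+n\,v(c_k),
\]
so that $h=n$, and let $L=L_k$.

A minimal solid torus of slope $\frac qp$ in $N_j^+$ satisfies \eqref{rotformula}. A Legendrian divide $L_0$ on its boundary has $\tb=pq$ and $\rot=pm-q$. So $\overline{\tb}\geq pq=\tb(L)+n$, and statements (1) and (2) follow from Theorem~\ref{main}.

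Let $L'=S_+^n(L_0)$. It has the same invariants as $L$, and $\slk(L_0)>\slk(L)$. So (3) follows from Theorem~\ref{main}(4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{qual2}]
The first statement was just proved. In genus one, $e_k=\frac1k$, $a_k=0$ and $c_k=\frac1{k-1}$. Theorem~\ref{main} with $k=2$ therefore covers all slopes in $(0,1)$.

Let $0<\frac qp\leq\frac1n$. For $2\leq k\leq n$ we have $h=0$ and $\nu=q$. So $T_2,\dots,T_n$ are non-destabilizable, with $\slk=pq-p+q$.

Suppose $T_k$ and $T_l$ become isotopic after $x<q$ stabilizations, where $k<l$. Then $S_+^xS_-^y(L_k)$ and $S_+^xS_-^y(L_l)$ are Legendrian isotopic for some $y\geq1$. The first is carried by a solid torus inside $N_k^+$. By Proposition~\ref{traverse} applied at level $l$, that solid torus is $l$-rigid. But it thickens to the slope $\frac1k>\frac1l$, contradicting Proposition~\ref{rigid}(1).
\end{proof}

\section{Other manifolds, and the converse}\label{sec:other}

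Lemma~\ref{mixed} is special to $S^3$. In other manifolds we use cyclic covers in its place.

\begin{proof}[Proof of Theorem~\ref{other}]
Take $k>m$ large and prime to $m$. Lemma~\ref{coframe} and Proposition~\ref{fill} give a contact structure on the exterior $M$ of $\K$ for which both fillings by $S^\pm(k)$ are, up to coorientation, supported by the open book. The complement of the binding of a supporting open book is tight \cite{EVV}. Its $n$-fold cyclic cover is tight too, being the complement of the binding for the monodromy $\phi^n$.

Suppose the solid torus thickens. Then $M$ contains a basic slice, of some sign $\pm$, from $e_k$ to a slope $e'>e_k$. Fill with $S^\mp(k)$. This solid torus contains a layer from slope $0$ to $e_k$ that misses the binding and has all its slices of sign $\mp$.

Pass to the $n$-fold cyclic cover, with $n$ prime to $m$. Slopes are divided by $n$, and the torus $\partial M$ lifts to one with two dividing curves of slope $e_{nk}$. Each of the two layers is universally tight, so it lifts to a layer all of whose slices have its sign.

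We have $a_{nk}\geq0$. The denominator of $c_{nk}$ is at least $(nk-1)/m$, so
\[
n\,c_{nk}-e_k\leq\frac{m}{k(nk-1)}.
\]
Thus $c_{nk}<e'/n$ for large $n$. The cover then contains adjacent basic slices of opposite signs, from $a_{nk}$ to $e_{nk}$ and from $e_{nk}$ to $c_{nk}$. Since $a_{nk}$ and $c_{nk}$ are Farey neighbors, their union is overtwisted. This is a contradiction.
\end{proof}

We end by showing that the other half of LaFountain's conjecture fails. This is a short consequence of two theorems of Etnyre and Honda.

\begin{proposition}\label{converse}
There is a fibered knot in $S^3$ that is neither strongly quasipositive nor uniformly thick.
\end{proposition}

\begin{proof}
Let $\mathcal J$ be the $(3,2)$-cable of the right-handed trefoil. It has genus $4$ and $\overline{\tb}=6$, and it has a non-destabilizable Legendrian representative $L$ with $\tb=5$ \cite{EH05}. Let $L'$ be a left-handed trefoil with maximal $\tb$, and let $\K$ be the knot type of $L\#L'$. It is fibered of genus $5$.

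By \cite{EH03}, Legendrian representatives of $\K$ correspond to pairs of representatives of the two summands, modulo moving stabilizations from one summand to the other. It follows that $\overline{\slk}(\K)\leq7-5+1<9$. So the Bennequin bound is not sharp, and $\K$ is not strongly quasipositive.

Neither $L$ nor $L'$ destabilizes, so the pair $(L,L')$ is equivalent to no other pair. Hence $L\#L'$ does not destabilize. Its Thurston-Bennequin invariant is one less than the maximum. Its standard neighborhood therefore lies in no standard neighborhood of a maximal representative.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CEM} A.~Chakraborty, J.~B.~Etnyre and H.~Min, \emph{Cabling Legendrian and transverse knots}, arXiv:2012.12148.

\bibitem{CEMR} R.~Chatterjee, J.~B.~Etnyre, H.~Min and T.~Rodewald, \emph{Cable links of uniformly thick knot types}, arXiv:2507.03185.

\bibitem{CM} A.~Christian and M.~Menke, \emph{A JSJ-type decomposition theorem for symplectic fillings of contact 3-manifolds}, arXiv:1807.03420.

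\bibitem{El89} Y.~Eliashberg, \emph{Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. 98 (1989).

\bibitem{El92} Y.~Eliashberg, \emph{Contact 3-manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier 42 (1992).

\bibitem{EH01} J.~B.~Etnyre and K.~Honda, \emph{Knots and contact geometry I: torus knots and the figure eight knot}, J. Symplectic Geom. 1 (2001).

\bibitem{EH03} J.~B.~Etnyre and K.~Honda, \emph{On connected sums and Legendrian knots}, Adv. Math. 179 (2003).

\bibitem{EH05} J.~B.~Etnyre and K.~Honda, \emph{Cabling and transverse simplicity}, Ann. of Math. 162 (2005).

\bibitem{ELT} J.~B.~Etnyre, D.~J.~LaFountain and B.~Tosun, \emph{Legendrian and transverse cables of positive torus knots}, Geom. Topol. 16 (2012); arXiv:1104.0550.

\bibitem{ELiT} J.~B.~Etnyre, Y.~Li and B.~Tosun, \emph{Knotted solid tori in contact manifolds}, arXiv:2502.15165.

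\bibitem{EVV} J.~B.~Etnyre and D.~S.~Vela-Vick, \emph{Torsion and open book decompositions}, Int. Math. Res. Not. (2010).

\bibitem{EVZ} J.~B.~Etnyre, D.~S.~Vela-Vick and R.~Zarev, \emph{Sutured Floer homology and invariants of Legendrian and transverse knots}, Geom. Topol. 21 (2017); arXiv:1408.5858.

\bibitem{GH} P.~Ghiggini and K.~Honda, \emph{Giroux torsion and twisted coefficients}, preprint (2008).

\bibitem{Hed08} M.~Hedden, \emph{Some remarks on cabling, contact structures, and complex curves}, Proceedings of the G\"okova Geometry-Topology Conference 2007.

\bibitem{Hed10} M.~Hedden, \emph{Notions of positivity and the Ozsv\'ath--Szab\'o concordance invariant}, J. Knot Theory Ramifications 19 (2010).

\bibitem{Honda} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).

\bibitem{HKM} K.~Honda, W.~H.~Kazez and G.~Mati\'c, \emph{Contact structures, sutured Floer homology and TQFT}, arXiv:0807.2431.

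\bibitem{Ju06} A.~Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006).

\bibitem{Ju10} A.~Juh\'asz, \emph{The sutured Floer homology polytope and taut depth-one foliations}, Geom. Topol. 14 (2010).

\bibitem{Ju16} A.~Juh\'asz, \emph{Cobordisms of sutured manifolds and the functoriality of link Floer homology}, Adv. Math. 299 (2016).

\bibitem{JZ} A.~Juh\'asz and I.~Zemke, \emph{Contact handles, duality, and sutured Floer homology}, Geom. Topol. 24 (2020); arXiv:1803.04401.

\bibitem{LaF} D.~J.~LaFountain, \emph{Studying uniform thickness II: transversely non-simple iterated torus knots}, Algebr. Geom. Topol. 11 (2011); arXiv:0909.1452.

\bibitem{LS} R.~Leigon and F.~Salmoiraghi, \emph{Equivalence of contact gluing maps in sutured Floer homology}, arXiv:2005.04827.

\bibitem{Ph} A.~Phillips, \emph{Submersions of open manifolds}, Topology 6 (1967).

\bibitem{TW} W.~P.~Thurston and H.~E.~Winkelnkemper, \emph{On the existence of contact forms}, Proc. Amer. Math. Soc. 52 (1975).

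\end{thebibliography}

\end{document}
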